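# Notes on the Kato Square Root Problem with Neumann Boundary Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\operatorname{div}A\nabla$ be uniformly elliptic, with the Neumann condition on an open set $\Omega\subset\mathbb R^d$. We show that Kato's identity $\operatorname{dom}L^{1/2}=H^1(\Omega)$ can fail in every dimension $d\ge3$. The coefficients can be real, constant and arbitrarily close to the identity, and $\Omega$ can be a bounded domain whose boundary is smooth except at one point. For $d\ge4$ the boundary can have any modulus of continuity weaker than Lipschitz. One step of the proof resembles Mei's embedding of the triangular projection into matrix valued paraproducts.

## 1 Introduction

Let $A$ be a measurable function on $\mathbb R^d$ with values in the complex $d\times d$ matrices. We call $A$ elliptic if, for some $\gamma>0$,
$$\|A(x)\|\le\gamma^{-1},\qquad \operatorname{Re}\langle A(x)\xi,\xi\rangle\ge\gamma|\xi|^2,\qquad x\in\mathbb R^d,\ \xi\in\mathbb C^d .$$
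For an open set $\Omega$, let $L=L_{A,\Omega}$ be the m-accretive operator on $L^2(\Omega)$ associated with the form
$$\int_\Omega\langle A\nabla u,\nabla v\rangle,\qquad u,v\in H^1(\Omega).$$
This is $-\operatorname{div}A\nabla$ with the Neumann (conormal) boundary condition. The square root problem asks whether
$$\operatorname{dom}L^{1/2}=H^1(\Omega).\tag{1.1}$$

If $A$ is Hermitian, or a constant multiple of a Hermitian function, the spectral theorem gives (1.1) on every open set. The general question goes back to Kato [11] and Lions [13]. McIntosh [16] showed that its analogue for abstract sectorial forms is false. The case of differential operators remained open; see [17].

For $d=1$, Auscher and Tchamitchian [3] proved (1.1) on all open sets. Auscher, Hofmann, Lacey, McIntosh and Tchamitchian [2] proved it on $\mathbb R^d$. Their theorem was extended to strongly Lipschitz domains in [4], and to rougher sets and mixed boundary conditions in [5] and [10]. The most general result we know is due to Bechtel, Egert and Haller-Dintelmann [6]. For the Neumann condition it covers locally uniform domains.

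Is any assumption on $\Omega$ needed? In particular, can the constant in
$$\|L^{1/2}u\|_2\le C\|u\|_{H^1(\Omega)}$$
be independent of $\Omega$, as it is in the Hermitian case? We know of no earlier counterexample to (1.1) on an open subset of Euclidean space. We give one here, and we begin with the question about constants. Write $\mathcal H_d$ for the set of complex multiples of Hermitian $d\times d$ matrices.

**Theorem 1.1.** *Let $A\notin\mathcal H_3$ be a constant elliptic $3\times3$ matrix. For every $k$ there are a bounded open set $\omega\subset\mathbb R^3$ with $C^\infty$ boundary and a function $u\in\operatorname{dom}L_{A,\omega}$ such that*
$$\|u\|_{H^1(\omega)}\le1,\qquad \|L_{A,\omega}^{1/2}u\|_2\ge k .$$

From this we obtain our main result.

**Theorem 1.2.** *Let $d\ge3$, and let $A$ be elliptic with $A(x)\notin\mathcal H_d$ on a set of positive measure. There is a bounded connected open set $\Omega\subset\mathbb R^d$, whose boundary is $C^\infty$ except at one point, such that neither of the spaces $\operatorname{dom}L_{A,\Omega}^{1/2}$ and $H^1(\Omega)$ contains the other.*

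*Suppose moreover that $d\ge4$, and that $\kappa:(0,\infty)\to(0,\infty)$ is nondecreasing with $\kappa(t)/t\to\infty$ as $t\to0$. Then $\Omega$ can be chosen so that, near the exceptional point and in suitable orthonormal coordinates, it is the region below the graph of a function $g$ with*
$$|g(x)-g(y)|\le\kappa(|x-y|)\qquad (x\neq y).$$

For $d\ge3$ this settles the question for real coefficients and for constant coefficients. A real $A$ satisfies (1.1) on every open set if and only if it is symmetric almost everywhere. A constant $A$ does so if and only if $A\in\mathcal H_d$. For example, the theorem applies to
$$A=I+\varepsilon(e_1\otimes e_2-e_2\otimes e_1),\qquad \varepsilon>0,$$
for which $L$ is the Laplacian with an oblique boundary condition. For $d\ge4$, the Lipschitz assumption of [4] cannot be replaced by Hölder continuity of every order below one.

One step has a precedent in Mei's work on paraproducts [18]. Mei lifts a vector $\alpha\in\mathbb C^n$ to the function $D\alpha$, where $D$ is the diagonal matrix of Rademacher functions. Martingale differences act on these functions as coordinate projections. A paraproduct with bounded symbol therefore contains the triangular projection, whose norm has order $\log n$ [12]. We use a similar lift with $D$ ranging over the whole unitary group. Scalar difference operators then act on $D\alpha$ as noncommuting matrices, and the triangular projection appears in their square roots. These difference operators can be built from thin plates in $\mathbb R^3$.

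The other ingredients also have precedents. Lemma 2.2 is a variant of McIntosh's example [16]. Maas and van Neerven [15] related square root estimates on Wiener space to those of an operator on the underlying Hilbert space. The approximation of graphs by thin structures is familiar from Colin de Verdière [9] and Camar-Eddine and Seppecher [7].

Our method does not decide the case $d=2$ or the Dirichlet problem.

## 2 Proof of Theorem 1.1

Inner products are linear in the first variable. An open set is called smooth if it is locally the region below a $C^\infty$ graph. For an m-accretive operator $T$ on a Hilbert space, put
$$K(T)=\sup\{\|T^{1/2}u\|:\ u\in\operatorname{dom}T,\ \|u\|^2+\operatorname{Re}\langle Tu,u\rangle\le1\}\in[0,\infty].$$
Write $K(A,\Omega)=K(L_{A,\Omega})$. By ellipticity, Theorem 1.1 says that $K(A,\omega)$ is unbounded as $\omega$ ranges over bounded smooth open sets.

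The definition gives
$$K(tT)\le K(T),\qquad 0<t\le1,\tag{2.1}$$
and a change of variables gives
$$K(r^2L_{A,\Omega})=K\big(A(a+r\,\cdot),\ r^{-1}(\Omega-a)\big),\qquad a\in\mathbb R^d,\ r>0.\tag{2.2}$$
We may also rotate $A$ and $\Omega$ together.

All passages to the limit will use the following lemma.

**Lemma 2.1.** *Let $T$ and $T_j$ be m-accretive on $H$ and $H_j$, and put $R=(1+T)^{-1}$, $R_j=(1+T_j)^{-1}$. Suppose that there are linear contractions $J_j:H\to H_j$ such that*
$$\|J_jf\|\to\|f\|,\qquad \|R_jJ_jf-J_jRf\|\to0,\qquad f\in H .$$
*Then $K(T)\le\liminf_jK(T_j)$.*

**Proof.** Writing $u=Rf$, we see that $K(T)$ is the best constant in
$$\|T^{1/2}Rf\|^2\le K(T)^2\operatorname{Re}\langle f,Rf\rangle .\tag{2.3}$$
The Cayley transform $W=2R-1$ is a contraction, and $T^{1/2}R=\frac12(1-W^2)^{1/2}$. The binomial series for this root has absolutely summable coefficients. Hence there are polynomials $p_l$ such that $\|p_l(R)-T^{1/2}R\|\to0$, uniformly over all m-accretive $T$.

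By induction on the degree, $\|p(R_j)J_jf-J_jp(R)f\|\to0$ for each polynomial $p$. It follows that
$$\|T_j^{1/2}R_jJ_jf\|\to\|T^{1/2}Rf\|.$$
By polarization, we also have $\langle J_jf,R_jJ_jf\rangle\to\langle f,Rf\rangle$. Now pass to the limit in (2.3) for $T_j$. ∎

In particular, $K(T)\le K(T')$ whenever an isometry intertwines the resolvents of $T$ and $T'$.

**Lemma 2.2.** *Let $c_1,c_2$ have positive real parts, with $c_1/c_2\notin\mathbb R$. Then $K(c_1S_1+c_2S_2)$ is unbounded as $S_1,S_2$ range over positive semidefinite matrices of all sizes.*

**Proof.** Suppose that $K_0$ is a bound for size $n$. Put $c=c_1+c_2$. Choose $0<r<1$, depending only on $c_1,c_2$, such that
$$\{c(1+z):|z|\le r\}\subset\{s_1c_1+s_2c_2:\ s_1,s_2>0\}.$$
Let $\Gamma$ be a Hermitian $n\times n$ contraction, let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ with $\lambda_j>0$, and set
$$M_z=c\Lambda(1+z\Gamma)\Lambda,\qquad |z|\le r .$$
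By the spectral theorem for $\Gamma$, each $tM_z$ with $t>0$ has the form $c_1S_1+c_2S_2$. Letting $t\to\infty$ in $K(tM_z)\le K_0$ gives
$$\|M_z^{1/2}\alpha\|^2\le K_0^2\operatorname{Re}\langle M_z\alpha,\alpha\rangle\le2|c|K_0^2\|\Lambda\alpha\|^2 .$$

The spectrum of $M_z$ lies in the open right half-plane, so $M_z^{1/2}$ is holomorphic in $z$. Let $Y$ be the derivative of $c^{-1/2}M_z^{1/2}$ at $0$. Then $\Lambda Y+Y\Lambda=\Lambda\Gamma\Lambda$, and Cauchy's estimate yields
$$\Big\|\Big(\frac{\lambda_j}{\lambda_j+\lambda_k}\Gamma_{jk}\Big)_{j,k}\Big\|=\|Y\Lambda^{-1}\|\le\frac{\sqrt2K_0}{r}.$$

Take $\Gamma_{jk}=i/(\pi(j-k))$ for $j\ne k$, and $\Gamma_{jj}=0$. This is a contraction by Hilbert's inequality. Take $\lambda_j=\rho^j$ and let $\rho\to\infty$. The matrix on the left tends to the lower triangular part of $\Gamma$. Testing on a constant vector, we get
$$\frac{\sqrt2K_0}{r}\ge\frac1{\pi n}\sum_{l=1}^{n-1}\frac{n-l}{l}\ge\frac{\log n-1}{\pi}.$$
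So no bound works for all $n$. ∎

**Remark.** Mei's diagonal construction already turns these matrices into differential operators. On $\mathbb T^n$, take integers $\lambda_k$ and put $D(x)=\operatorname{diag}(e^{i\lambda_kx_k})$. The function $\sum_k\alpha_ke^{i\lambda_kx_k}$ has gradient $iD\Lambda\alpha$. So the operator with coefficients $D(1+z\Gamma)D^*$ acts on $\alpha$ as $\Lambda(1+z\Gamma)\Lambda$. In that example the dimension grows and the coefficients change with $n$. We need to keep both fixed.

We first choose coordinates, using the following fact:
$$\text{an elliptic matrix outside }\mathcal H_d\text{ has a compression to some real 2-plane that is outside }\mathcal H_2.\tag{2.4}$$
Indeed, suppose that all such compressions of $A$ are in $\mathcal H_2$. On the complexification of each plane, the nonzero values $\langle A\xi,\xi\rangle$ then share one argument $\theta$. Any two real vectors lie in a common plane, so $\theta$ does not depend on the plane. All principal $2\times2$ blocks of $e^{-i\theta}A$ are thus Hermitian, and $A\in\mathcal H_d$.

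Now fix $A$ as in Theorem 1.1 and apply (2.4) to $A^{-1}$. After a rotation, the upper left $2\times2$ block of $A^{-1}$ is outside $\mathcal H_2$. Let $\widetilde A$ be the inverse of this block. It is elliptic and lies outside $\mathcal H_2$. For $\xi,\zeta\in\mathbb C^2$ and $\eta\in\mathbb C$,
$$A(\xi,\eta)=(\zeta,0)\quad\Longrightarrow\quad\zeta=\widetilde A\xi .\tag{2.5}$$

Let $Q=(0,1)^2$ and $b(u,v)=\int_Q\langle\widetilde A\nabla u,\nabla v\rangle$. Consider disjoint closed squares $P_1,\dots,P_q\subset Q$, which we call pads. For $z\in\mathbb C^q$, put
$$V_z=\{u\in H^1(Q):\ u=z_j\text{ a.e. on }P_j\text{ for all }j\}.$$
By the Lax–Milgram lemma there is a unique $h_z\in V_z$ with $b(h_z,v)=0$ for all $v\in V_0$. Define a $q\times q$ matrix $N$ by
$$\langle Nz,y\rangle=b(h_z,v),\qquad v\in V_y .$$
The right side does not depend on the choice of $v$. Taking $v=h_z$ shows that $N$ is accretive. Taking $h_z=1$, and then $v=1$, shows that its row sums and column sums vanish.

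**Lemma 2.3.** *There are pads and vectors $z^1,z^2\in\mathbb C^q$ such that the numbers $c_l=\langle Nz^l,z^l\rangle$ have positive real parts and $c_1/c_2\notin\mathbb R$.*

**Proof.** Fix $0<\sigma<1$. Divide $Q$ into $k^2$ equal squares, and put a concentric pad of side $\sigma/k$ in each. Let $p$ be a Lipschitz function on $[0,1]$ with $p'=0$ on the projections of the pads and $p'=1$ elsewhere.

For a unit vector $\xi\in\mathbb C^2$, put $g(x)=\xi_1p(x_1)+\xi_2p(x_2)$. Then $g\in V_z$ for some $z$, and $\|\nabla g-\xi\|_2=\sqrt\sigma$. The function $v=h_z-g$ belongs to $V_0$, so $b(v,v)=-b(g,v)$. Therefore
$$\|\nabla v\|_2^2\le C\sqrt\sigma\,\|\nabla v\|_2+C\Big|\int_Q\nabla v\Big|,\tag{2.6}$$
where $C$ depends only on $\widetilde A$. In particular, $\|\nabla v\|_2$ is bounded independently of $k$.

Poincaré's inequality on the small squares gives $\|v\|_2\le C_\sigma/k$. Thus $v\to0$ weakly in $H^1(Q)$ as $k\to\infty$, and the last term of (2.6) tends to zero. Hence
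$$\limsup_{k\to\infty}\|\nabla h_z-\xi\|_2\le(C+1)\sqrt\sigma .$$
So $\langle Nz,z\rangle=b(h_z,h_z)$ is arbitrarily close to $\langle\widetilde A\xi,\xi\rangle$ if we take $\sigma$ small and then $k$ large.

Since $\widetilde A\notin\mathcal H_2$, there are two unit vectors $\xi$ for which the numbers $\langle\widetilde A\xi,\xi\rangle$ have different arguments. Apply the construction to both, with the same $\sigma$ and $k$. ∎

Fix these pads. By a *network* we mean an accretive matrix $G$ on some $\mathbb C^m$ given by
$$\langle Gu,y\rangle=\sum_ew_e\,\langle N(u\circ e),\,y\circ e\rangle .\tag{2.7}$$
Here $e$ runs over the maps $\{1,\dots,q\}\to\{1,\dots,m\}$, the weights $w_e$ are nonnegative, and $u\circ e=(u_{e(j)})_{j\le q}$. The next lemma is where we use the lift $\alpha\mapsto D\alpha$.

**Lemma 2.4.** *$K(G)$ is unbounded as $G$ ranges over all networks.*

**Proof.** Let $M=c_1S_1+c_2S_2$, where $S_1,S_2$ are positive semidefinite $n\times n$ matrices. By Lemma 2.2 it suffices to show that $K(M)\le\sup_GK(G)$.

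For $l=1,2$, $1\le j\le q$ and $\delta>0$, define $2n\times2n$ matrices
$$X_l=\begin{pmatrix}0&0\\S_l^{1/2}&0\end{pmatrix},\qquad Y_{l,j}=z^l_jX_l-\overline{z^l_j}X_l^*,\qquad U_{l,j}=\exp(\delta Y_{l,j}).$$
The $U_{l,j}$ are unitary. Since the row and column sums of $N$ vanish,
$$M_\delta:=\delta^{-2}\sum_{l,i,j}N_{ij}U_{l,i}^*U_{l,j}=\delta^{-2}\sum_{l,i,j}N_{ij}(U_{l,i}-1)^*(U_{l,j}-1).$$
This matrix is accretive because $N$ is. As $X_l^2=0$, we have
$$Y_{l,i}^*Y_{l,j}=\overline{z^l_i}z^l_j\,X_l^*X_l+z^l_i\overline{z^l_j}\,X_lX_l^* .$$
Also $X_l^*X_l=S_l\oplus0$ and $X_lX_l^*=0\oplus S_l$. So, as $\delta\to0$, the matrix $M_\delta$ converges to a block diagonal matrix whose first block is $M$. Lemma 2.1 gives
$$K(M)\le\liminf_{\delta\to0}K(M_\delta).\tag{2.8}$$

Fix $\delta$. Let $\mathbb U$ be the unitary group of $\mathbb C^{2n}$ with its Haar probability measure. Define unitary operators on $L^2(\mathbb U)$ by $\tau_Uf(D)=f(DU)$, and set
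$$\mathcal G=\delta^{-2}\sum_{l,i,j}N_{ij}\,\tau_{U_{l,i}}^*\tau_{U_{l,j}} .$$
This operator is bounded and accretive, with
$$\langle\mathcal Gf,g\rangle=\delta^{-2}\sum_l\int_{\mathbb U}\sum_{i,j}N_{ij}\,f(DU_{l,j})\,\overline{g(DU_{l,i})}\,dD .\tag{2.9}$$
For $\alpha\in\mathbb C^{2n}$, put
$$f_\alpha(D)=\sqrt{2n}\,\langle D\alpha,e_1\rangle .$$
The map $\alpha\mapsto f_\alpha$ is an isometry, and $\tau_Uf_\alpha=f_{U\alpha}$. Therefore $\mathcal Gf_\alpha=f_{M_\delta\alpha}$, and
$$K(M_\delta)\le K(\mathcal G).\tag{2.10}$$

As a probability space, $\mathbb U$ is isomorphic to $[0,1]$. Let $E_k$ be the resulting dyadic conditional expectations, and let $G_k$ be the compression of $\mathcal G$ to the range of $E_k$. Identify this range with $\mathbb C^m$, $m=2^k$, through the atoms $F_1,\dots,F_m$. By (2.9), $G_k$ is a network, with weights
$$w_e=m\delta^{-2}\sum_l\big|\{D:\ DU_{l,j}\in F_{e(j)}\text{ for all }j\}\big| .$$
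If $u=(1+\mathcal G)^{-1}f$, then
$$(1+G_k)E_ku-E_kf=E_k\mathcal G(E_ku-u)\to0 .$$
Lemma 2.1, with $J_k=E_k$, gives $K(\mathcal G)\le\liminf_kK(G_k)$. Together with (2.8) and (2.10), this proves the lemma. ∎

We next approximate a network by open subsets of $\mathbb R^3$.

**Lemma 2.5.** *For every network $G$ we have $K(G)\le\sup_\Omega K(A,\Omega)$, where $\Omega$ ranges over the bounded open subsets of $\mathbb R^3$.*

**Proof.** Write points as $(x,x_3)\in\mathbb R^2\times\mathbb R$, and discard the terms of (2.7) with $w_e=0$. Choose translates $a_e+Q$ with disjoint closures in the plane $x_3=0$. Give the pad $a_e+P_j$ the label $e(j)$.

Choose pairwise disjoint connected sets $O_1,\dots,O_m\subset\{x_3>0\}$ with these properties:

- each $O_\nu$ is a finite union of bounded open boxes;
- $O_\nu$ contains the open cube standing on each pad with label $\nu$;
- all the $O_\nu$ have the same volume $\mu$.

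To obtain them, take one distant box for each label and join it to the cubes with that label by polygonal arcs. In three dimensions these arcs can avoid each other and all the other cubes and boxes. Cover the arcs by small boxes, and then lengthen the distant boxes to equalize the volumes.

Let $\Omega_\varepsilon$ be the union of the sets $O_\nu$, the plates $(a_e+Q)\times(-\varepsilon w_e,0)$, and the relative interiors of the pads. This set is open. We apply Lemma 2.1 to
$$T_\varepsilon=\frac\mu\varepsilon L_{A,\Omega_\varepsilon},\qquad J_\varepsilon f=\mu^{-1/2}\sum_\nu f_\nu1_{O_\nu}.$$

Fix $f\in\mathbb C^m$, and let $u_\varepsilon=(1+T_\varepsilon)^{-1}\sum_\nu f_\nu1_{O_\nu}$. Then
$$\int u_\varepsilon\overline\psi+\frac\mu\varepsilon\int\langle A\nabla u_\varepsilon,\nabla\psi\rangle=\sum_\nu f_\nu\int_{O_\nu}\overline\psi,\qquad\psi\in H^1(\Omega_\varepsilon).\tag{2.11}$$
Taking $\psi=u_\varepsilon$ gives $\|u_\varepsilon\|_2^2+\varepsilon^{-1}\|\nabla u_\varepsilon\|_2^2\le C$. We let $\varepsilon\to0$ and pass to subsequences as needed. By Poincaré's inequality, $u_\varepsilon$ converges in $H^1(O_\nu)$ to a constant $u_\nu$. Put $u=(u_\nu)\in\mathbb C^m$.

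Rescale the plate $e$ by setting
$$v_{e,\varepsilon}(x,s)=u_\varepsilon(a_e+x,\varepsilon w_es),\qquad(x,s)\in Q\times(-1,0).$$
The energy bound shows that $\nabla_xv_{e,\varepsilon}$ and $(\varepsilon w_e)^{-1}\partial_sv_{e,\varepsilon}$ are bounded in $L^2$. The trace of $v_{e,\varepsilon}$ on $P_j\times\{0\}$ equals the trace from the cube above it. It therefore converges to $u_{e(j)}$ in $L^2(P_j)$.

It follows that $v_{e,\varepsilon}$ is bounded in $H^1$. Its weak limit $v_e$ is independent of $s$ and belongs to $V_{u\circ e}$. Let $\eta_e$ be the average in $s$ of the weak limit of $(\varepsilon w_e)^{-1}\partial_sv_{e,\varepsilon}$.

First use in (2.11) the function equal to $x_3\chi(x-a_e)$ on the plate $e$ and zero elsewhere, with $\chi\in C_c^\infty(Q)$. It belongs to $H^1(\Omega_\varepsilon)$ because it vanishes at $x_3=0$. In the limit we find that the third component of $A(\nabla v_e,\eta_e)$ is zero. By (2.5),
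$$A(\nabla v_e,\eta_e)=(\widetilde A\nabla v_e,0).$$

Next let $y\in\mathbb C^m$ and $\psi_e\in V_{y\circ e}$. Use the function equal to $y_\nu$ on $O_\nu$ and to $\psi_e(x-a_e)$ on the plate $e$. After division by $\mu$, the limit of (2.11) is
$$\langle u,y\rangle+\sum_ew_e\,b(v_e,\psi_e)=\langle f,y\rangle .$$
The case $y=0$ shows that $v_e=h_{u\circ e}$. The general case then reads $(1+G)u=f$.

Thus $u$ does not depend on the subsequence. The integral of $|u_\varepsilon|^2$ over the plates is $O(\varepsilon)$, so the hypotheses of Lemma 2.1 hold. We get $K(G)\le\liminf K(T_\varepsilon)$. By (2.2), each $K(T_\varepsilon)$ equals $K(A,\Omega)$ for a dilate $\Omega$ of $\Omega_\varepsilon$. ∎

The last lemma of this section holds in every dimension and for variable coefficients.

**Lemma 2.6.** *Let $A_j,A$ be elliptic with a common constant $\gamma$, and let $\Omega_j,\Omega\subset\mathbb R^d$ be open. Assume that $A_j\to A$ and $1_{\Omega_j}\to1_\Omega$ in $L^1_{\rm loc}$, and that each compact subset of $\Omega$ lies in $\Omega_j$ for large $j$. Assume also that either $\Omega$ is smooth or $\Omega_j\subset\Omega$ for all $j$. Then*
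$$K(A,\Omega)\le\liminf_jK(A_j,\Omega_j).$$

**Proof.** Let $J_j$ be extension by zero followed by restriction to $\Omega_j$. For $f\in L^2(\Omega)$, put $u_j=(1+L_{A_j,\Omega_j})^{-1}J_jf$ and $F_j=\nabla u_j$, and extend both by zero. They are bounded in $L^2(\mathbb R^d)$. Let $(u,F)$ be the weak limit of a subsequence. The assumptions on $\Omega_j$ imply that $u$ and $F$ vanish off $\Omega$, and that $F=\nabla u$ in $\Omega$.

Multiplication by $A_j$ and by $A_j^*$ converges strongly on $L^2$, so we can pass to the limit in the weak equation. If $\Omega_j\subset\Omega$, we use arbitrary test functions in $H^1(\Omega)$. If $\Omega$ is smooth, we use $C_c^\infty(\mathbb R^d)$, whose restrictions are dense in $H^1(\Omega)$ [1, Theorem 3.22]. In both cases $u=(1+L_{A,\Omega})^{-1}f$.

Moreover,
$$\|u_j\|_2^2+\int\langle A_jF_j,F_j\rangle=\int f\overline{u_j}\ \longrightarrow\ \int f\overline u=\|u\|_2^2+\int\langle AF,F\rangle .$$
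Expanding and using the weak convergence, we obtain
$$\|u_j-u\|_2^2+\operatorname{Re}\int\langle A_j(F_j-F),F_j-F\rangle\to0 .$$
So $u_j\to u$ in $L^2(\mathbb R^d)$, and Lemma 2.1 applies. ∎

**Proof of Theorem 1.1.** By Lemmas 2.4 and 2.5, $K(A,\Omega)$ is unbounded over bounded open sets $\Omega\subset\mathbb R^3$. Each such set is an increasing union of bounded smooth open sets. By Lemma 2.6, $K(A,\omega)$ is unbounded over bounded smooth open sets as well. ∎

## 3 Proof of Theorem 1.2 and Application to Parabolic Equations

Write $\mathbb R^d_-=\{x_d<0\}$ and $x=(x',x_d)$. We first move the examples of Theorem 1.1 to the boundary of a half-space.

**Lemma 3.1.** *Let $d\ge3$, and let $A$ be a constant elliptic matrix whose upper left $3\times3$ block $A'$ is outside $\mathcal H_3$. For every $k$ there is a connected smooth open set $\Theta\supset\mathbb R^d_-$ such that $\Theta\setminus\mathbb R^d_-$ is bounded and $K(A,\Theta)>k$. If $d\ge4$, one can take*
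$$\Theta=\{x_d<h(x')\},\qquad0\le h\in C_c^\infty(\mathbb R^{d-1}).$$

**Proof.** Choose a bounded smooth open set $\omega\subset\mathbb R^3$ with $K(A',\omega)>k$.

Suppose that $d=3$. Translate $\omega$ so that its closure lies in $\{x_3>0\}$. The operator on $\mathbb R^3_-\cup\omega$ is a direct sum, so $K(A,\mathbb R^3_-\cup\omega)>k$. Join the finitely many components of $\omega$ to $\mathbb R^3_-$ by thin tubes with rounded junctions. By Lemma 2.6, the inequality persists when the added volume is small enough.

Suppose now that $d\ge4$. Let $\Sigma=\omega\times\mathbb R^{d-3}$, with variables $(x,y)$. We claim that
$$K(A,\Sigma)\ge K(A',\omega).\tag{3.1}$$
Choose real $\chi_j\in C_c^\infty(\mathbb R^{d-3})$ with $\|\chi_j\|_2=1$ and $\|\nabla\chi_j\|_2\to0$, and put $J_jf=f(x)\chi_j(y)$. Let $u=(1+L_{A',\omega})^{-1}f$, and let $A''$ be the lower left $(d-3)\times3$ block of $A$. For $\psi\in H^1(\Sigma)$, the equation for $u$ gives
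$$\int_\Sigma\Big((J_ju-J_jf)\overline\psi+\langle A\nabla J_ju,\nabla\psi\rangle\Big)=\int_\Sigma u\,\langle A(0,\nabla\chi_j),\nabla\psi\rangle+\int_\Sigma\chi_j\langle A''\nabla u,\nabla_y\psi\rangle .$$
Integrate the last term by parts in $y$. The right side is then bounded in modulus by $C\|u\|_{H^1}\|\nabla\chi_j\|_2\|\psi\|_{H^1}$. Taking $\psi=J_ju-(1+L_{A,\Sigma})^{-1}J_jf$ shows that this difference tends to zero. Lemma 2.1 proves (3.1).

Choose $\theta_j\in C_c^\infty(\omega\times\mathbb R^{d-4})$ with $0\le\theta_j\le1$, equal to $1$ on any given compact subset for large $j$. The sets $\{x_d<2j\theta_j(x')-j\}$ converge to $\Sigma$ in the sense of Lemma 2.6. By translation invariance, $h=2j\theta_j$ works for large $j$. ∎

**Proof of Theorem 1.2.** Choose a Lebesgue point of $A$ at which its value is outside $\mathcal H_d$, and take this point as the origin. By (2.4), we may rotate so that Lemma 3.1 applies to $A(0)$. It then applies to $A(0)^*$ too.

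Put $A_k=A$ for even $k$ and $A_k=A^*$ for odd $k$. Choose $\Theta_k$ as in Lemma 3.1, with $K(A_k(0),\Theta_k)>k$. By Lemma 2.6, every sufficiently large $\rho_k$ has the following property: if an open set $\Omega'$ agrees with $\Theta_k$ in the ball $B(0,\rho_k)$, and $\widehat A$ is elliptic with constant $\gamma$, then
$$\int_{B(0,\rho_k)}\|\widehat A-A_k(0)\|\le\rho_k^{-1}\quad\Longrightarrow\quad K(\widehat A,\Omega')>k .\tag{3.2}$$
Indeed, a sequence of exceptions with radii tending to infinity would contradict that lemma. Fix such a $\rho_k\ge1$ with $\Theta_k\setminus\mathbb R^d_-\subset B(0,\rho_k/2)$.

We choose numbers $r_k\in(0,1)$ successively, and put
$$a_k=4\rho_kr_ke_1,\qquad B_k=B(a_k,\rho_kr_k).$$
Since $0$ is a Lebesgue point,
$$\int_{B(0,\rho_k)}\|A_k(a_k+r_kx)-A_k(0)\|\,dx\le r_k^{-d}\int_{B(0,5\rho_kr_k)}\|A-A(0)\|\to0\qquad\text{as }r_k\to0 .$$
Take $r_k$ so small that this integral is at most $\rho_k^{-1}$ and $5\rho_kr_k<\rho_{k-1}r_{k-1}$, where $\rho_0r_0=1$. The balls $B_k$ then have disjoint closures, lie in $B(0,1)$, and accumulate only at the origin.

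Let $\Omega_0\subset\mathbb R^d_-$ be a bounded connected smooth open set containing $\mathbb R^d_-\cap B(0,1)$. Define
$$\Omega=\Omega_0\cup\bigcup_{k\ge1}\big(B_k\cap(a_k+r_k\Theta_k)\big).$$
This set is bounded, open and connected, and its boundary is smooth away from the origin. The set $r_k^{-1}(\Omega-a_k)$ agrees with $\Theta_k$ in $B(0,\rho_k)$. By (2.1), (2.2) and (3.2),
$$K(A_k,\Omega)\ge K(r_k^2L_{A_k,\Omega})>k .$$
Let $L=L_{A,\Omega}$. Since $L^*=L_{A^*,\Omega}$, we have proved that
$$K(L)=K(L^*)=\infty.\tag{3.3}$$

If $H^1(\Omega)\subset\operatorname{dom}L^{1/2}$, the closed graph theorem gives $K(L)<\infty$, contrary to (3.3).

If $\operatorname{dom}L^{1/2}\subset H^1(\Omega)$, the same theorem shows that $(1+L)^{-1/2}$ is bounded from $L^2$ to $H^1$. For $u\in\operatorname{dom}L^*$, $f\in L^2$ and $v=(1+L)^{-1/2}f$, we then have
$$|\langle f,(1+L^*)^{1/2}u\rangle|=\Big|\langle v,u\rangle+\int_\Omega\langle A\nabla v,\nabla u\rangle\Big|\le C\|f\|_2\|u\|_{H^1}.$$
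Since $(L^*)^{1/2}(1+L^*)^{-1/2}$ is bounded, this gives $K(L^*)<\infty$, again contrary to (3.3).

Finally, let $d\ge4$ and $\Theta_k=\{x_d<h_k(x')\}$. In $B(0,1)$, the set $\Omega$ is the region below the graph of
$$g=\sum_kg_k,\qquad g_k(x')=r_kh_k\big((x'-a_k')/r_k\big).$$
Choose $t_k>0$ so that $\|\nabla h_k\|_\infty t\le2^{-k}\kappa(t)$ for $0<t\le t_k$. In choosing $r_k$, require also that $r_k\|h_k\|_\infty\le2^{-k}\kappa(t_k)$. Then $|g_k(x')-g_k(y')|\le2^{-k}\kappa(|x'-y'|)$ for all $x'\ne y'$. Summing over $k$ completes the proof. ∎

**Question.** Does (1.1) hold on every open subset of $\mathbb R^2$? The sets $O_\nu$ in Lemma 2.5 must pass one another without meeting, so our construction needs a third dimension.

We end with a consequence for the parabolic equation $\partial_tu+Lu=0$. In the Hermitian case, initial data of finite energy always give a square integrable time derivative.

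**Corollary 3.2.** *For $A$ and $\Omega$ as in Theorem 1.2, there is $u_0\in H^1(\Omega)$ such that*
$$\int_0^1\|\partial_te^{-tL}u_0\|_2^2\,dt=\infty .$$

**Proof.** Since $-L$ generates an analytic semigroup, the integral is finite exactly when $u_0$ belongs to the real interpolation space $(L^2,\operatorname{dom}L)_{1/2,2}$ [8]. For an m-accretive operator on a Hilbert space, this space is $\operatorname{dom}L^{1/2}$ [13, 14]. Take $u_0\in H^1(\Omega)\setminus\operatorname{dom}L^{1/2}$. ∎
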